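\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newcommand{\rr}{\mathbb R}
\newcommand{\s}{\mathrm s}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Av}[1]{\Big\langle #1\Big\rangle}

\begin{document}

\noindent
{\bf\Large Singularity dominated strong fluctuations: exact constants, uniformity and universality}

\begin{quote}\small
We find the asymptotic form of an arbitrary real moment of the modulus of the characteristic polynomial of a $\beta$-ensemble, for every $\beta>0$, uniformly as the argument approaches the spectrum. The moment is a Gaussian factor times a function of the distance measured in eigenvalue spacings. This function is the same for the circular ensemble and for the bulk of regular one-cut ensembles on the line. Its behaviour at the origin gives the Berry--Keating exponent with an explicit constant. The result extends to joint moments at several points, and so includes the Fisher--Hartwig formula for root singularities on the line. The hard edge of the Jacobi ensemble is also treated.
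\end{quote}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

Moments of characteristic polynomials of random matrices serve as models for mean values of zeta and $L$-functions \cite{KS00}. A sufficiently negative moment is infinite on the support of the spectrum, and one asks how it grows as the support is approached. The basic example is
\begin{equation}\label{avg}
\Av{\prod_{l=1}^N|z-e^{i\theta_l}|^{2\mu}}_{{\rm C}\beta{\rm E}_N},
\end{equation}
where the angles have density proportional to $\prod_{l<l'}|e^{i\theta_l}-e^{i\theta_{l'}}|^\beta$. Put $k=-2\mu$. For $k\ge1$, Berry and Keating \cite{BK02} argued that clusters of $j$ nearly degenerate eigenvalues dominate and produce a divergence with exponent
\begin{equation}\label{BK}
\delta=j\Big(k-1-\frac\beta2(j-1)\Big),\qquad j={\rm int}\Big[\frac{k-1}\beta+1\Big],
\end{equation}
with an extra logarithm when $(k-1)/\beta$ is an integer. Their prediction concerns large matrices, with the distance to the spectrum measured in mean spacings. In that regime it was confirmed for the GOE and integer $k$ by Fyodorov and Keating \cite{FyK03}, and for unitary invariant ensembles and even $k$ by Strahov and Fyodorov \cite{SF03}. For general $\beta$ and $k$, Forrester and Keating \cite{FK04} proved that (\ref{avg}) has the predicted order of magnitude at fixed $N$. Their upper and lower bounds contain unspecified constants depending on $N$, so they give neither an asymptotic formula nor information as $N\to\infty$.

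We will prove that for all $\beta>0$ and all real $\mu$, as $N\to\infty$,
\begin{equation}\label{intro1}
\Av{\prod_{l=1}^N|z-e^{i\theta_l}|^{2\mu}}_{{\rm C}\beta{\rm E}_N}
\sim(1-|z|^2)^{-2\mu^2/\beta}\,\Psi_\mu\Big(N\log\frac1{|z|}\Big)
\end{equation}
uniformly for $e^{-1}\le|z|<1$. The function $\Psi_\mu$ is continuous and positive, $\Psi_\mu(y)\to1$ as $y\to\infty$, and
\begin{equation}\label{intro2}
\Psi_\mu(y)\mathop{\sim}_{y\to0}A(\mu)\,(2y)^{2\mu^2/\beta}\,y^{-\delta},
\end{equation}
with an extra factor $\log(1/y)$ in the predicted cases. Here $\delta=0$ for $k<1$, and $A(\mu)$ is given explicitly in (\ref{A}). Thus one formula joins the singularity dominated regime to the Gaussian regime of Szeg\H o and Johansson \cite{Jo88}. For $\beta=2$ and $2\mu>-1$ this transition was described by Claeys, Its and Krasovsky \cite{CIK11} in terms of Painlev\'e V.

The same $\Psi_\mu$ governs the bulk of regular one-cut $\beta$-ensembles on the line. This proves the Berry--Keating conjecture in its original scaling, with its constant, for all of these ensembles. Moreover, joint moments factorize whenever the points are separated by a growing number of spacings. These statements make up Theorem \ref{main}.

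For exponents $2\mu>-1$ the points may be placed on the support, and Theorem \ref{main} becomes a Fisher--Hartwig formula of the kind conjectured by Forrester and Frankel \cite{FF04}. On the circle this formula was recently proved by Chhaibi, M\'eliot, Najnudel and Nikeghbali \cite{CMNN26}, with a power error bound. For points merging at an arbitrary mesoscopic rate they assume that the negative exponents sum to more than $-2$, a restriction not needed here. On the line the formula was known for $\beta=2$ \cite{Kr07,BWW18}, and for a single even power in the classical $\beta$-ensembles (see \cite{ShF25}).

Forrester and Keating also considered the Jacobi ensemble J$\beta$E$_N$, with density proportional to
\begin{equation}\label{jac}
\prod_{l=1}^Nx_l^a(1-x_l)^b\prod_{l<l'}|x_l-x_{l'}|^\beta,\qquad 0<x_l<1,\quad a,b>-1,
\end{equation}
as the argument approaches the endpoint $1$. Theorem \ref{edge} is the analogue of (\ref{intro1}) and (\ref{intro2}) in this case.

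We do not use Jack polynomials. Down to a distance of a fixed large number of spacings, a change of variables turns the average into a Gaussian factor times the mean of an almost local functional. Such changes of variables go back to Johansson \cite{Jo88,Jo98} and were developed in \cite{Sh14,BFG15,BLS18}; here the remainder is not small, and we identify its limit. Below that distance we condition on the eigenvalues outside a microscopic window and are left with a cluster integral. The method gives no rate of convergence. It is not applied here to soft edges, or to several points at a bounded microscopic distance from each other.

\section{Cluster integrals}
\subsection{Definitions}

Fix $\beta>0$ and $\mu\in\rr$, and put $k=-2\mu$. Two cases are treated together:
\begin{align*}
\text{bulk:}&\quad \Omega=[-1,1],\quad b=0,\quad \chi_y(t)=(t^2+y^2)^{1/2};\\
\text{edge:}&\quad \Omega=[0,1],\quad b>-1,\quad \chi_y(t)=t+y.
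\end{align*}
Set
\begin{equation}\label{jdelta}
k_l=b+1+\beta(l-1),\qquad j=\#\{l\ge1:k_l\le k\},\qquad \delta=\sum_{l=1}^j(k-k_l).
\end{equation}
In the bulk case this agrees with (\ref{BK}). Call $k$ \emph{critical} if $j\ge1$ and $k=k_j$. Let
\[
\varphi_\mu(y)=y^{-\delta}\log(e+1/y)\quad(k\text{ critical}),\qquad \varphi_\mu(y)=y^{-\delta}\quad(\text{otherwise}).
\]
With $\Delta_n$ the Vandermonde product, the cluster integrals are
\[
I_n(w,y)=\int_{\Omega^n}|\Delta_n(t)|^\beta\prod_{l=1}^n|t_l|^b\,w(t_l)\,\chi_y(t_l)^{-k}\,dt .
\]

\subsection{Integration formulas}

The Selberg and Morris integrals (see \cite{Fo10}) are
\begin{align*}
S_n(a,b)&=\int_{[0,1]^n}|\Delta_n(t)|^\beta\prod_lt_l^a(1-t_l)^b\,dt\\
&=\prod_{l=0}^{n-1}\frac{\Gamma(a+1+l\beta/2)\,\Gamma(b+1+l\beta/2)\,\Gamma(1+(l+1)\beta/2)}{\Gamma(a+b+2+(n+l-1)\beta/2)\,\Gamma(1+\beta/2)},\\
M_n(\gamma)&=\int_{[-\pi,\pi]^n}|\Delta_n(e^{i\theta})|^\beta\prod_l|1+e^{i\theta_l}|^\gamma\frac{d\theta_l}{2\pi}
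=\prod_{l=0}^{n-1}\frac{\Gamma(1+\gamma+l\beta/2)\,\Gamma(1+(l+1)\beta/2)}{\Gamma(1+\gamma/2+l\beta/2)^2\,\Gamma(1+\beta/2)}.
\end{align*}
For $k>k_n$, let $Z_n$ be the integral $I_n(1,1)$ with $\Omega$ replaced by $\rr$ (bulk) or $\rr_+$ (edge), and let $Z_0=1$. Put $\gamma=k-k_n-1$. The substitutions $t=\tan(\theta/2)$ and $t=u/(1-u)$ give
\[
Z_n=\pi^n2^{-n\gamma-\beta n(n-1)/2}M_n(\gamma)\quad\text{(bulk)},\qquad Z_n=S_n(b,\gamma)\quad\text{(edge)}.
\]
Define $c_j=Z_j$ if $k$ is not critical. If $k$ is critical, define $c_j=2jZ_{j-1}$ in the bulk case and $c_j=jZ_{j-1}$ in the edge case. For $N\ge j$ put, in the two cases respectively,
\begin{equation}\label{AN}
A_N=\binom Nj\frac{c_j}{(2\pi)^j}\frac{M_{N-j}(\beta j-k)}{M_N(0)},\qquad
A^{\rm J}_N=\binom Njc_j\frac{S_{N-j}(a,b+\beta j-k)}{S_N(a,b)}.
\end{equation}
By Stirling's formula, $\mathcal F(\gamma)=\lim_NN^{-\gamma^2/2\beta}M_N(\gamma)/M_N(0)$ exists and is positive for $\gamma>-1$, and
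\begin{equation}\label{A}
A(\mu):=\lim_{N\to\infty}N^{\delta-2\mu^2/\beta}A_N
=\frac{c_j}{j!}\Big(\frac{\Gamma(1+\beta/2)}{2\pi(\beta/2)^{\beta/2}}\Big)^j\mathcal F(\beta j-k)>0 .
\end{equation}

\subsection{Two estimates}

Let $w\ge0$ be continuous at $0$, with $|t|^bw$ integrable. If $|t_1|\le\dots\le|t_n|$ then $|\Delta_n|\le\prod_l|2t_l|^{l-1}$. Hence
\begin{equation}\label{prodbound}
I_n(w,y)\le n!\,2^{\beta n(n-1)/2}\prod_{l=1}^n\int_\Omega|t|^{k_l-1}w(t)\chi_y(t)^{-k}dt .
\end{equation}
As $y\to0$, the $l$th factor is $O(y^{k_l-k})$, $O(\log(1/y))$ or $O(1)$ according as $k_l<k$, $k_l=k$ or $k_l>k$. So $I_n=O(\varphi_\mu)$, and $I_n=o(\varphi_\mu)$ if $n<j$.

\begin{lem}\label{cluster}
For $n\ge j$,
\[
\lim_{y\to0}\frac{I_n(w,y)}{\varphi_\mu(y)}=\binom njc_j\,w(0)^j\int_{\Omega^{n-j}}|\Delta_{n-j}(t)|^\beta\prod_l|t_l|^{b+\beta j-k}w(t_l)\,dt .
\]
The convergence is uniform for $w$ in compact subsets of $C(\Omega)$. A continuous symmetric factor inserted in $I_n$ appears in the limit with $j$ of its arguments set to zero.
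\end{lem}

\begin{proof}
Let $B(R)$ be the integral of the integrand of $Z_j$ over $\max_l|t_l|\le R$. If $k$ is not critical, $B(R)\to c_j$. If $k$ is critical, dominated convergence gives $RB'(R)\to c_j$, so $B(R)\sim c_j\log R$. By scaling, the measure $\varphi_\mu(y)^{-1}|\Delta_j|^\beta\prod_l|t_l|^b\chi_y(t_l)^{-k}dt$ therefore gives each cube $(\epsilon\Omega)^j$ a mass tending to $c_j$. By the argument for (\ref{prodbound}), the mass outside the cube tends to zero, even after $\prod_lw(t_l)$ is inserted.

In $I_n$, integrate first over the $j$ variables of smallest modulus, which can be chosen in $\binom nj$ ways. After division by $\varphi_\mu(y)$, this inner integral tends to $c_jw(0)^j\prod_{l>j}|t_l|^{\beta j}$ and is at most $C\prod_{l>j}|t_l|^{\beta j}$. Since $b+\beta j-k>-1$, dominated convergence applies to the outer integral. A continuous factor is carried through unchanged. Uniformity holds because, by (\ref{prodbound}), the maps $w\mapsto I_n(w,y)/\varphi_\mu(y)$ are uniformly Lipschitz on bounded sets.
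\end{proof}

In particular, for fixed $N\ge j$ and $\epsilon\to0^+$,
\begin{equation}\label{fixedN}
\Av{\prod_l|e^{-\epsilon}-e^{i\theta_l}|^{2\mu}}_{{\rm C}\beta{\rm E}_N}\sim A_N\varphi_\mu(\epsilon),\qquad
\Av{\prod_l(1+\epsilon-x_l)^{2\mu}}_{{\rm J}\beta{\rm E}_N}\sim A^{\rm J}_N\varphi_\mu(\epsilon).
\end{equation}
To let $N$ grow we need a bound with controlled dependence on $n$ and $w$.

\begin{lem}\label{crude}
Let $L\ge1$ and $\Lambda\ge2$. Let $w\ge0$ be continuous, with $\frac12\le w(t)\le2$ for $|t|\le1/\Lambda$. Then for $0<y\le L$,
\[
I_n(w,y)/I_n(w,L)\le C\varphi_\mu(y)\big((n+1)\Lambda\big)^{Cn},
\]
where $C$ depends only on $\beta,b,k,L$.
\end{lem}

\begin{proof}
This is trivial if $k\le0$ or $n=0$. Otherwise, at the cost of a factor $C^n$, it suffices to bound the mean of $\prod_l\chi_y(t_l)^{-k}$ for the probability density proportional to $|\Delta_n|^\beta\prod_l|t_l|^bw(t_l)$.

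Put $\Omega'=\Lambda^{-1}\Omega$ and $\Sigma_\nu=k_1+\dots+k_\nu$. Condition on $t_{\nu+1},\dots,t_n$, and let $P(t)=\prod_{l>\nu}(t-t_l)$. By Markov's inequality for polynomials, $|P|\ge\frac12\max_{\Omega'}|P|$ on some interval in $\Omega'$ of length $c/(n^2\Lambda)$. This interval contains $\nu$ intervals of length $c'/(n^3\Lambda)$, separated by at least that distance from each other and from $0$. Placing one variable in each bounds the conditional normalization from below. It follows that the density of $(t_1,\dots,t_\nu)$ on $(\Omega')^\nu$ is at most
\[
H^{\Sigma_\nu}|\Delta_\nu|^\beta\prod_{l\le\nu}|t_l|^b,\qquad H=(2n\Lambda)^C\ge\Lambda .
\]
Put $\epsilon=1/(2H)$ and split the mean according to the set of variables with $|t_l|\le\epsilon$. It is at most
\[
\sum_{\nu=0}^n\binom n\nu\epsilon^{-k(n-\nu)}H^{\Sigma_\nu}\epsilon^{\Sigma_\nu-k\nu}I_\nu(1,y/\epsilon)
\le\epsilon^{-kn}\sum_{\nu=0}^n\binom n\nu2^{-\Sigma_\nu}I_\nu(1,y).
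\]
By (\ref{prodbound}), $2^{-\Sigma_\nu}I_\nu(1,y)\le\nu!\,C^{\nu+1}\varphi_\mu(y)$, and the result follows.
\end{proof}

\section{Local statistics}
\subsection{Definitions}

Consider the density proportional to
\begin{equation}\label{ens}
\prod_{l<l'}|\s(x_l-x_{l'})|^\beta\prod_{l=1}^Ne^{-\beta NV(x_l)/2}
\end{equation}
in either of two settings.

\emph{The circle.} Here $x_l\in\rr/2\pi\mathbb Z$, $\s(v)=2\sin(v/2)$, $V=0$ and $\rho=1/2\pi$. Distances are taken modulo $2\pi$, and every point is a bulk point.

\emph{The line.} Here $\s(v)=v$, and $V$ is real analytic with $V'(x)\sim c\,{\rm sgn}(x)|x|^{d-1}$ at infinity, for some $c>0$, $d\ge2$. We assume that $V$ is regular and one-cut. This means that, after an affine change of variable, the equilibrium density is $\rho(x)=\pi^{-1}r(x)\sqrt{1-x^2}$ with $r$ analytic and positive on $[-1,1]$, and that $V(x)/2-\int\log|x-x'|\rho(x')dx'$ is minimal exactly on $[-1,1]$. Bulk points range over a fixed compact subset of $(-1,1)$. The Gaussian ensemble is $V=2x^2$, $r=2$.

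Write $\sigma=\sum_l\delta_{x_l}$ and $\xi=\sigma-N\rho\,dx$, and let $D(E,x)=\int_E^xd\xi$. The \emph{local variable} at a bulk point $E$ is $t=2\pi N\rho(E)(x-E)$, and the \emph{local process} is the configuration in this variable. The $L^n$ norm of a random variable is written $\|\cdot\|_n$.

For the Jacobi ensemble put $x_l=\cos^2(\theta_l/2)$ and let $\sigma=\sum_l(\delta_{\theta_l}+\delta_{-\theta_l})$, a configuration of $2N$ points on the circle. Up to a constant, the logarithm of the density of the $\theta_l$ is
\begin{equation}\label{sym}
\frac12\Big(\frac\beta2\iint_{x\ne x'}\log|\s(x-x')|\,d\sigma\,d\sigma+\sum_{x_0\in\{0,\pi\}}\alpha_{x_0}\int\log|\s(x-x_0)|\,d\sigma\Big),
\end{equation}
where $\alpha_0=2b+1-\beta/2$ and $\alpha_\pi=2a+1-\beta/2$. We define $\xi$ and $D$ as on the circle, with $2N$ in place of $N$.

If every point is moved by a diffeomorphism $T(x)=x+u(x)$, the density (\ref{ens}), Jacobian included, is multiplied by $e^J$, where
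\begin{gather}
J=\frac\beta2\iint K\,d\sigma\,d\sigma+\Big(1-\frac\beta2\Big)\sigma(\log T')-\frac{\beta N}2\sigma(V\circ T-V),\label{J}\\
K(x,x')=\log\frac{\s(Tx-Tx')}{\s(x-x')}.\nonumber
\end{gather}
Put $q(x,x')=(u(x)-u(x'))/\s(x-x')$. For small $q$, Taylor expansion gives
\begin{equation}\label{K}
K=qK_1=\s'(x-x')q+q^2K_2=\s'(x-x')q-\tfrac12q^2+q^3K_3 .
\end{equation}
The $K_\nu$ are smooth functions of $(q,x-x')$, with bounded derivatives. On the line they depend on $q$ only, and these functions are the circular ones evaluated at $x-x'=0$.

\subsection{Counting eigenvalues}

On the line we use three known facts. Let $W(z)=\int(x-z)^{-1}d\xi(x)$. By \cite[Theorem 1.1]{BMP22}, for $z=E+i\eta$ with $|E|\le1$ and $0<\eta\le\eta_0$,
\begin{equation}\label{BMP}
\|W(z)\|_n\le C\sqrt n/\eta+Cn|z^2-1|^{-1/2}\qquad(n\ge1).
\end{equation}
By the Wasserstein concentration inequality of \cite{MM14}, every $1$-Lipschitz function $\phi$ satisfies
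\begin{equation}\label{MM}
\|\xi(\phi)\|_n\le C\sqrt{N\log N+n}.
\end{equation}
Finally, the probability that some eigenvalue lies outside a given neighbourhood of $[-1,1]$ is $O(e^{-cN})$ \cite{BG13,BMP22}.

\begin{prop}\label{count}
On the circle, on the line and for the Jacobi ensemble, for all bulk points $E$, all $x$ and all $n\ge1$,
\[
\|D(E,x)\|_n\le C\sqrt n\,(1+N|x-E|)^{2/5}.
\]
\end{prop}

\begin{proof}
We first obtain (\ref{BMP}) on the circle, without its second term, by the method of \cite{BMP22}. Put $\phi(x)=\frac12\cot\frac{x-z}2$, $U=\sigma(\phi)$ and $P=U^2+N^2/4$. Then $W=U-iN/2$ is the Stieltjes transform of the periodic extension of $\xi$. The identity
\[
(\phi(x)-\phi(x'))\tfrac12\cot\tfrac{x-x'}2=-\tfrac14-\phi(x)\phi(x')
\]
and integration by parts give
\[
\tfrac\beta2\av{PF}=(1-\tfrac\beta2)\av{\sigma(\phi')F}+\Av{\sum_l\phi(x_l)\partial_{x_l}F}.
\]
Take $F=P^{n-1}\bar P^n$. For $\eta\le1$ we have $|\phi|\le C/\eta$ and $|\phi'|\le{\rm Im}\,\phi/\eta$, so
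\[
\av{|P|^{2n}}\le C\eta^{-1}\av{|U||P|^{2n-1}}+Cn\eta^{-2}\av{|U|^2|P|^{2n-2}}.
\]
Since $|U|^2\le|P|+N^2$, H\"older's inequality gives $\|P\|_{2n}\le C(\sqrt nN/\eta+n/\eta^2)$. Since ${\rm Im}\,U>0$, we have $|P|\ge|W|\max(N/2,|W|)$. Hence $\|W\|_{2n}\le C\sqrt n/\eta$.

For the Jacobi ensemble use the vector field $\phi(\theta)-\phi(-\theta)$, which vanishes at $0$ and $\pi$. By (\ref{sym}) the computation is the same with $2N$ points, apart from the extra terms $\alpha_{x_0}(-N/2-\phi(x_0)U)$ beside $\sigma(\phi')$. These too are $O(|U|/\eta)$, because ${\rm Im}\,U\ge cN\eta$.

Now put $d=|x-E|+1/N$. On the line we may assume $|x|\le1$, since the number of points outside $[-1,1]$ is $D(E,-1)-D(E,1)$. The quantity $\pi D(E,x)$ is the imaginary part of $\int W\,dz$ along the path that rises from $E$ to height $\min(d,\eta_0)$, crosses horizontally and descends to $x$. The inequality
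\[
\Big|\arctan\frac\eta v-\frac{\eta v}{v^2+\eta^2}\Big|\le\frac{C\eta^2}{v^2+\eta^2}
\]
shows that the piece from $x+i/N$ to $x$ contributes at most $C+C|W(x+i/N)|/N$, and likewise at $E$. Thus
\[
\|D(E,x)\|_n\le C\sqrt n\log(1+Nd)+Cnd ,
\]
and the last term is present only on the line.

On the line, approximating the indicator function from both sides by Lipschitz functions and using (\ref{MM}) also gives $\|D(E,x)\|_n\le CN^{1/2}(N\log N+n)^{1/4}$. The minimum of this bound and $nd$ is at most $C\sqrt n(Nd)^{2/5}$. To see this, take their geometric mean if $n\le N\log N$, and their geometric mean with weights $\frac23,\frac13$ otherwise.
\end{proof}

\subsection{Local limits}

For the circular and Gaussian ensembles, the local process at a bulk point, which may depend on $N$, converges to the process Sine$_\beta$ \cite{KSt09,VV09,Na14}. This process is stationary and ergodic \cite{AS26,Go26}. We need a joint version of the convergence for general $V$. (For one point and rational $\beta$ see also \cite{BH26}.)

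\begin{prop}\label{local}
On the circle or the line, let $E_1,\dots,E_m$ be bulk points with $N|E_p-E_{p'}|\to\infty$ for $p\ne p'$. Their local processes converge jointly to independent copies of ${\rm Sine}_\beta$.
\end{prop}

\begin{proof}
Start with the circular and Gaussian ensembles. We use an argument of Mermin--Wagner type, in the form due to Pfister \cite{Pf81}. Given $\tau\in\rr$ and $\epsilon>0$, choose $v\in C_c^\infty(\rr)$, equal to $\tau$ near $0$, with
\[
\iint\Big(\frac{v(t)-v(t')}{t-t'}\Big)^2dt\,dt'\le\epsilon .
\]
This is possible because a point has zero logarithmic capacity. Let $T_\pm=x\pm u$ be the maps $t\mapsto t\pm v(t/R)$ in the local variable at $E_1$. Then $-\av{J_\pm}\ge0$ is the relative entropy of the moved ensemble with respect to the original one. By (\ref{J}) and (\ref{K}),
\[
|J_++J_-|\le C\iint q^2\,d\sigma\,d\sigma+CN\sigma(u^2).
\]
By Proposition \ref{count}, the numbers of points in bulk intervals of length $1/N$ have bounded second moments. Points at macroscopic distance from $E_1$ contribute $O(R/N)$ to the mean of the right side, and so does the last term. The rest is bounded by a Riemann sum for the double integral above. So the mean is at most $C\epsilon$ when $N\to\infty$ and then $R\to\infty$.

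By Pinsker's inequality, $T_+$ changes the law by at most $C\sqrt\epsilon$ in total variation. On compact sets, $T_+$ translates the first local process by $\tau$ and leaves the others fixed. Hence every joint limit is invariant under translation of its first component alone. The conditional mean of a function of the other components, given the first, is then translation invariant, and so is constant by ergodicity. The same holds for each component, which proves independence.

For general $V$ we use the change of variables of Shcherbina \cite{Sh14}. The increasing map $\zeta$ carrying the semicircle law to $\rho$ is an analytic diffeomorphism of a neighbourhood of $[-1,1]$. Condition both ensembles on having no points outside corresponding small neighbourhoods. The pull-back of the $V$-ensemble then has density proportional to $e^Q$ with respect to the Gaussian ensemble, where
\[
Q=\frac\beta2\iint\log\frac{\zeta(x)-\zeta(x')}{x-x'}\,d\xi\,d\xi+\Big(1-\frac\beta2\Big)\xi(\log\zeta').
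\]
The terms of order $N$ cancel by the two equilibrium conditions, which continue analytically past $\pm1$. For both conditioned ensembles, $\av{|W(z)|^2}=O(1)$ on contours surrounding the neighbourhood \cite{BG13}. By Cauchy's formula, $Q$ and its gradient are therefore tight under both laws. Consequently the densities are uniformly integrable, with normalizing constants bounded away from $0$ and $\infty$.

The map $T_+$ moves a tight number of points by $O(1/N)$, so it changes $Q$ by $o(1)$ in probability. We may thus include $Q$ among the other components in the argument above. In any limit under the Gaussian law, $Q$ is independent of the local processes, so weighting by $e^Q$ does not change their law. Finally, $\zeta$ matches the local variables asymptotically.
\end{proof}

\section{Random matrix averages as local functionals}

Let $\ell_z(x)=\log|1-e^{i(z-x)}|$ on the circle and $\ell_z(x)=\log|z-x|$ on the line. We study $\av{e^{\sigma(f)}}$ for
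\begin{equation}\label{f}
f=h+\sum_{p=1}^m2\mu_p\ell_{z_p},\qquad z_p=E_p+i\eta_p,\qquad y_p=2\pi N\rho(E_p)\eta_p .
\end{equation}
The real numbers $\mu_p$ are fixed, and so is the real analytic function $h$, which has bounded derivative. The $z_p$ may depend on $N$ in any way subject to
\begin{equation}\label{sep}
E_p\text{ a bulk point},\qquad0<\eta_p\le1,\qquad N|z_p-z_{p'}|\to\infty\quad(p\ne p').
\end{equation}

Expand $f(x)=\sum\hat f_ne^{inx}$ on the circle, and $f(\cos\theta)=\sum_{n\ge0}\hat f_n\cos n\theta$ on the line. Define
\[
\psi[f]=-2\tilde f\quad\text{(circle)},\qquad
\psi[f](x)=\frac1{r(x)}\int_{-1}^1\frac{f(x)-f(x')}{x-x'}\frac{dx'}{\pi\sqrt{1-x'^2}}\quad\text{(line)},
\]
where $\tilde f$ is the conjugate function. The Gaussian factor of \cite{Jo88,Jo98} is
\begin{equation}\label{G}
G_N[f]=\exp\Big(N\int f\rho+\Big(\frac1\beta-\frac12\Big)\int\psi[f]'\rho+\frac1{2\beta}\int f'\psi[f]\rho\Big).
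\end{equation}
The last term in the exponent equals $\frac2\beta\sum_{n\ge1}n|\hat f_n|^2$ on the circle and $\frac1{4\beta}\sum_{n\ge1}n\hat f_n^2$ on the line. For $h=0$ it is $-\frac2\beta\sum_{p,p'}\mu_p\mu_{p'}\,\mathcal C(z_p,z_{p'})$, where respectively
\begin{equation}\label{cov}
\mathcal C(z,z')=\log|1-e^{i(z-\bar z')}|,\qquad \mathcal C(z,z')=\log|(1-\omega\omega')(1-\omega\bar\omega')|,
\end{equation}
with $z=\frac12(\omega+1/\omega)$, $|\omega|<1$, and similarly for $z'$.

\begin{prop}\label{transport}
Suppose that all $y_p\ge L$, where $L$ is a sufficiently large constant. Then Proposition \ref{count} holds also for the ensemble weighted by $e^{\sigma(f)}$. Every sequence of $N$ has a subsequence along which $y_p\to y_p^\infty\in[L,\infty]$ and the following hold.

(i) $\av{e^{\sigma(f)}}/G_N[f]\to\prod_p\mathcal Z_p$, where $0<\mathcal Z_p<\infty$, and $\mathcal Z_p=1$ if $y_p^\infty=\infty$.

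(ii) In the weighted ensemble, the local processes at the $E_p$ with $y_p^\infty<\infty$ converge to independent processes without fixed atoms.

The number $\mathcal Z_p$ and the law of the $p$th limit process depend only on $\beta,\mu_p,y_p^\infty$ and a number $\tau_p$, which is bounded independently of $L$. On the circle with $m=1$ and $h=0$, any prescribed $\tau_1$ may be used, provided $L$ is large in terms of $|\tau_1|$.
\end{prop}

\begin{proof}
Constants in this proof do not depend on $L$.

\emph{The change of variables.} Let
\[
\Xi u(x)=\int\s'(x-x')q(x,x')\rho(x')dx'-\tfrac12V'(x)u(x).
\]
On the support of $\rho$, this is minus the principal value of $\int(\s'/\s)(x-x')u(x')\rho(x')dx'$. The Fourier or Chebyshev expansion therefore gives $f+\Xi\psi[f]=\hat f_0$ there. On the line this identity extends by analyticity to a fixed neighbourhood of $[-1,1]$.

Write $f=\sum_pf_p$, where $f_p=2\mu_p\ell_{z_p}$, with $h$ added to $f_1$. Put
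\[
u_p=\psi[f_p]/(\beta N),\qquad u=\sum_pu_p,\qquad T(x)=x+u(x).
\]
On the line, multiply $u_p$ by a fixed smooth cutoff that equals $1$ near $[-1,1]$ and is supported where $r>0$. On the circle, we are free to add a constant of order $1/N$ to $u_1$.

Summing the series gives
\begin{equation}\label{psi}
\psi[\ell_z](x)=2\arg(1-e^{i(z-x)}),\qquad
\psi[\ell_z](\cos\theta)=\frac{\arg(1-\omega e^{i\theta})+\arg(1-\bar\omega e^{i\theta})}{\pi\rho(\cos\theta)}
\end{equation}
on the circle and the line respectively. Set
\[
\lambda_p(x)=N|x-z_p|,\qquad\lambda=\min_p\lambda_p\ge cL,\qquad\partial=N^{-1}d/dx .
\]
Then $|\partial^\nu(Nu_p)|\le C\lambda_p^{-\nu}$ for $0\le\nu\le3$. This follows from (\ref{psi}) in the bulk, and from the integral defining $\psi$ elsewhere. Also $|\partial^\nu f_p|\le C\lambda_p^{-\nu}$ for $\nu=1,2$ near the support of $u$. The quotient $q_p$ formed from $u_p$ satisfies
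\begin{equation}\label{qbound}
|\partial_x^\nu\partial_{x'}^{\nu'}q_p|\le\frac{C\lambda_p(x)^{-\nu}\lambda_p(x')^{-\nu'}}{\lambda_p(x)+\lambda_p(x')}\qquad(\nu,\nu'\in\{0,1\}).
\end{equation}
Indeed, if $N|x-x'|\le\frac12\max(\lambda_p(x),\lambda_p(x'))$, write the difference of $u_p$ as an integral of $u_p'$; otherwise differentiate the quotient directly. The same bound holds for $q=\sum_pq_p$ with $\lambda$ in place of $\lambda_p$. In particular $|q|\le C/L$, so $T$ is a diffeomorphism, and for any bounded function $F$ of the configuration
\begin{equation}\label{cv}
\av{e^{\sigma(f)}F}=\av{e^{\sigma(f\circ T)+J}\,F\circ T}.
\end{equation}

\emph{The exponent.} Write $V\circ T=V+V'u+u^2V_2=V+V'u+\frac12V''u^2+u^3V_3$. Insert this, (\ref{K}) and $\sigma=N\rho\,dx+\xi$ in (\ref{J}). The equilibrium condition gives, by symmetrization,
\[
\iint\s'q\,\rho\rho=\int V'u\rho,\qquad\iint q^2\rho\rho+\int V''u^2\rho=-2\int u\,(\Xi u)'\rho=\frac2{\beta N}\int f'u\rho .
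\]
We obtain the exact identity
\begin{equation}\label{exact}
\sigma(f\circ T)+J=\log G_N[f]+\Theta,\qquad\Theta=\xi(f_{\rm out})+\sum_p\Theta_p,
\end{equation}
where $f_{\rm out}=f+\beta N\Xi u-\hat f_0$ and
\begin{align*}
\Theta_p&=d_p+\xi(g_p)+\frac\beta2\iint q_pK_1\,d\xi\,d\xi,\\
g_p&=f_p\circ T-f_p+\beta N\int q_pqK_2\,\rho(x')dx'-\frac{\beta N}2u_puV_2+\Big(1-\frac\beta2\Big)u_p'K_1|_{x'=x},\\
d_p&=N\int\Big(f_p\circ T-f_p-f_p'u-\frac{\beta N}2u_pu^2V_3+\Big(1-\frac\beta2\Big)u_p'u'K_2|_{x'=x}\Big)\rho\,dx\\
&\quad+\frac{\beta N^2}2\iint q_pq^2K_3\,\rho\rho .
\end{align*}

On the circle $f_{\rm out}=0$. On the line $f_{\rm out}$ vanishes near $[-1,1]$ and is uniformly Lipschitz. So $\xi(f_{\rm out})=0$ outside an event of probability $O(e^{-cN})$, while its exponential moments are $e^{o(N)}$ by (\ref{MM}). Hence $\av{e^{C|\xi(f_{\rm out})|}}\to1$ for every $C$.

\emph{Bounds.} Put $\Phi_p=\lambda_p^{-1/2}\lambda^{-1}$. By (\ref{qbound}),
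\[
|\partial_x\partial_{x'}(q_pK_1)|+|\partial_x(q_pqK_2)|+|q_pq^2K_3|\le\frac{C}{(\lambda_p(x)+\lambda_p(x'))\lambda(x)\lambda(x')}\le C\Phi_p(x)\Phi_p(x').
\]
The remaining terms of $\partial g_p$, and the first integrand in $d_p$, are $O(\lambda_p^{-1}\lambda^{-1})$ and so $O(\Phi_p)$. Integrate each $d\xi$ by parts against $D(E_p,\cdot)$. There are no boundary terms, because the integrands are periodic or vanish at infinity. Define
\[
X_p(R)=\int_{\lambda_p\ge R}\big(1+|D(E_p,x)|\big)\Phi_p(x)\,N\,dx,\qquad X_p=X_p(N\eta_p).
\]
Then $|\Theta_p|\le CX_p(1+X_p)$. The part of $\Theta_p$ in which some integration variable has $\lambda_p\ge R$ is at most $CX_p(R)(1+X_p)$. By Proposition \ref{count},
\begin{equation}\label{X}
\|X_p(R)\|_n\le C\sqrt n\,R^{-1/20}\int\lambda^{-21/20}N\,dx\le C\sqrt n\,R^{-1/20}.
\end{equation}
In particular $\|X_p\|_n\le C\sqrt nL^{-1/20}$. For $L$ large this gives $\av{e^{2|\Theta|}}\le C$. Since $T$ moves points by $O(1/N)$, (\ref{cv}) and the Cauchy--Schwarz inequality transfer Proposition \ref{count} to the weighted ensemble.

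\emph{Limits.} If $y_p\to\infty$, then $\Theta_p\to0$ in probability by (\ref{X}). Suppose $y_p\to y<\infty$, and pass to the local variable at $E_p$. By (\ref{sep}), the $u_{p'}$ with $p'\ne p$ are asymptotically constant there. By (\ref{psi}), along a subsequence $T$ converges locally uniformly, with its derivatives, to
\[
t\mapsto t+\frac{4\mu_p}\beta\arctan\frac ty+\tau_p .
\]
Here $\tau_p$ is bounded because $|Nu|\le C$, and on the circle it can be prescribed through the free constant in $u_1$. Similarly $f_p$ converges, up to a constant, to $\mu_p\log(t^2+y^2)$. The measure $N\rho\,dx$ converges to $dt/2\pi$, the $K_\nu$ converge to their values at $x-x'=0$, and the terms containing $V$ tend to zero.

Thus all integrands in $\Theta_p$ have limits depending only on $\beta,\mu_p,y,\tau_p$. By (\ref{X}) the tails are uniformly small in probability. By Proposition \ref{local}, the pairs consisting of $\Theta_p$ and the local process at $E_p$ converge to independent pairs. In each limiting pair, the first entry is a functional of Sine$_\beta$ determined by these four parameters. Since $e^\Theta$ is bounded in $L^2$, assertions (i) and (ii) follow from (\ref{cv}) and (\ref{exact}).
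\end{proof}

\section{Asymptotic forms}

In this section $\varphi_\mu$, $j$, $\delta$ and $I_n$ refer to the bulk case.

\begin{thm}\label{main}
For every $\beta>0$ and $\mu\in\rr$ there is a continuous function $\Psi_\mu:(0,\infty)\to(0,\infty)$, depending only on $\beta$ and $\mu$, with
\[
\lim_{y\to\infty}\Psi_\mu(y)=1,\qquad\Psi_\mu(y)\mathop{\sim}_{y\to0}A(\mu)(2y)^{2\mu^2/\beta}\varphi_\mu(y),
\]
such that the following holds. For the ensemble (\ref{ens}) on the circle or the line, and for $f$ as in (\ref{f}) and (\ref{sep}),
\begin{equation}\label{mainf}
\Av{\prod_{l=1}^Ne^{f(x_l)}}\mathop{\sim}_{N\to\infty}G_N[f]\prod_{p=1}^m\Psi_{\mu_p}(y_p).
\end{equation}
No lower bound on the $\eta_p>0$ is required.
\end{thm}

\begin{proof}
It suffices to work along subsequences, so assume $y_p\to y_p^\infty\in[0,\infty]$. Choose a large $L$ different from all the $y_p^\infty$, and let $\mathcal P=\{p:y_p^\infty<L\}$. For $p\in\mathcal P$, raise $z_p$ vertically until $y_p=L$. Call the resulting function $f^*$, and write $\av\cdot_*$ for the ensemble weighted by $e^{\sigma(f^*)}$. Proposition \ref{transport} applies to $f^*$.

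\emph{The Gaussian factors.} By (\ref{cov}), $\mathcal C(z,z')-\log|z-\bar z'|$ is uniformly continuous. The terms of (\ref{G}) pairing $h$ with $\ell_z$ are continuous in $z$ up to the real axis. So is $\int\psi[\ell_z]'\rho=-\int\psi[\ell_z]\rho'$, by dominated convergence. Using (\ref{sep}) for the terms with $p\ne p'$, we get
\begin{equation}\label{split}
\frac{\av{e^{\sigma(f)}}}{G_N[f]}\sim\frac{\av{e^{\sigma(f^*)}}}{G_N[f^*]}\,\av{e^{\xi(f-f^*)}}_*\prod_{p\in\mathcal P}\Big(\frac{y_p}L\Big)^{2\mu_p^2/\beta}.
\end{equation}

\emph{Conditioning.} For $p\in\mathcal P$, let $\Omega_p$ be the window $|t|\le1$ in the local variable at $E_p$, and let $n_p=\sigma(\Omega_p)$. Put $v_p=f_p-f_p^*$; on the circle subtract the constant $\mu_p(\eta_p^*-\eta_p)$, which does not affect $\xi(v_p)$. Then $v_p=2\mu_p\log(\chi_{y_p}/\chi_L)+o(1)$ uniformly on $\Omega_p$. Outside $\Omega_p$ we have $|v_p|\le Ct^{-2}$ and $|dv_p/dt|\le C|t|^{-3}$. Define
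\begin{align*}
B_p&=\int_{\Omega_p^c}v_p\,d\xi-N\int_{\Omega_p}v_p\rho\,dx,\\
\log w_p(t)&=\beta\int_{\Omega_p^c}\log\Big|\frac{\s(x-x')}{\s(E_p-x')}\Big|\,d\xi(x')-\beta N\int_{\Omega_p}\log\Big|\frac{\s(x-x')}{\s(E_p-x')}\Big|\,\rho(x')dx',
\end{align*}
where $x\in\Omega_p$ has local coordinate $t$. By the equilibrium condition, $w_p$ is the one-body weight produced in $\Omega_p$ by $V$ and by the points outside $\Omega_p$, normalized by $w_p(0)=1$.

Condition on the $n_p$ and on the points outside all the windows. By (\ref{sep}), there are deterministic $\epsilon_N\to0$ such that the logarithm of the interaction between two points in different windows varies by at most $\epsilon_N$. The same is true of $h$, and of $f^*_{p'}$ and $v_{p'}$ with $p'\ne p$, on $\Omega_p$. Within a window we may also replace $\s(v)$ by $v$ with an error of this size. Hence
\begin{equation}\label{cond}
\av{e^{\xi(f-f^*)}}_*=\Av{e^{O(\epsilon_N(1+\sum n_p^2))}\prod_{p\in\mathcal P}e^{B_p}\frac{I_{n_p}(w_p,y_p)}{I_{n_p}(w_p,L)}}_*,
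\end{equation}
where the $p$th integrals are taken with $k=-2\mu_p$.

Write $D_p(t)=D(E_p,x)$, and put
\[
Y_p=1+|D_p(1)|+|D_p(-1)|+\int_{|t|>1}|D_p(t)|\,t^{-2}dt,\qquad\Lambda_p=2+2\sup_{|t|\le1/2}|(\log w_p)'(t)|.
\]
Integration by parts shows that $n_p$, $|B_p|$ and $\Lambda_p$ are at most $CY_p$. By Proposition \ref{transport}, $\|Y_p\|_n\le C\sqrt n$ in the weighted ensemble. By Lemma \ref{crude}, the quantity averaged in (\ref{cond}), divided by $\prod_{\mathcal P}\varphi_{\mu_p}(y_p)$, is at most
\[
C\exp\Big(C\sum_p\big(Y_p\log(1+Y_p)+\epsilon_NY_p^2\big)\Big).
\]
This is bounded in $L^2$ for large $N$.

The same integration by parts shows that the region $|t'|>R$ contributes $O(R^{-3/5})$ in mean to $B_p$, and to $\log w_p$ uniformly on the window. So by Proposition \ref{transport}(ii), the triples $(n_p,B_p,w_p)\in\mathbb Z_{\ge0}\times\rr\times C[-1,1]$ converge in law to independent triples. The law of the $p$th depends only on $\beta,\mu_p,y_p^\infty,L,\tau_p$. By Lemma \ref{cluster}, the ratio $I_n(w,y)/(\varphi_\mu(y)I_n(w,L))$ extends to a continuous function of $(w,y)$ for $w(0)=1$ and $0\le y\le L$. We may therefore pass to the limit in (\ref{cond}).

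Let $\hat\varphi_p=(2y_p)^{2\mu_p^2/\beta}\varphi_{\mu_p}(y_p)$ if $y_p^\infty=0$, and $\hat\varphi_p=1$ otherwise. With (\ref{split}) we have shown that
\begin{equation}\label{lim}
\frac{\av{e^{\sigma(f)}}}{G_N[f]\prod_p\hat\varphi_p}\longrightarrow\prod_p\mathcal L_p .
\end{equation}
Each $\mathcal L_p$ is finite and depends only on $\beta,\mu_p,y_p^\infty,L,\tau_p$. It is positive if $y_p^\infty>0$, and equals $1$ if $y_p^\infty=\infty$.

\emph{Identification.} Apply (\ref{lim}) to the circle with one point, $h=0$, exponent $\mu_p$, and the same $L$ and $\tau_p$. This is allowed for large $L$, because $\tau_p$ is bounded independently of $L$. It shows that $\mathcal L_p$ is the limit of the corresponding circular ratio along \emph{every} sequence $N\to\infty$, $y\to y_p^\infty$. Hence $\mathcal L_p$ depends only on $\beta$, $\mu_p$ and $y_p^\infty$. In particular we may define
\[
\Psi_\mu(y)=\lim_{N\to\infty}(1-e^{-2y/N})^{2\mu^2/\beta}\Av{\prod_l|e^{-y/N}-e^{i\theta_l}|^{2\mu}}_{{\rm C}\beta{\rm E}_N}.
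\]
Since the limit exists along every such sequence, a diagonal argument shows that $\Psi_\mu$ is continuous and tends to $1$ at infinity. It also shows that $\Psi_\mu(y)/((2y)^{2\mu^2/\beta}\varphi_\mu(y))$ tends, as $y\to0$, to the value of $\mathcal L$ at $y^\infty=0$. This value can be computed along a sequence on which $y\to0$ as fast as we please. By (\ref{fixedN}) and (\ref{A}) it equals $A(\mu)>0$. Now (\ref{lim}) is (\ref{mainf}).
\end{proof}

On the circle with $m=1$ and $h=0$, (\ref{mainf}) is (\ref{intro1}). Combining it with (\ref{fixedN}) for bounded $N$ sharpens the circular result of \cite{FK04} as follows.

\begin{cor}
Uniformly in $N\ge\max(j,1)$, as $N(1-|z|)\to0^+$,
\[
\Av{\prod_{l=1}^N|z-e^{i\theta_l}|^{2\mu}}_{{\rm C}\beta{\rm E}_N}\sim A_NN^\delta\,\varphi_\mu\big(N(1-|z|)\big).
\]
\end{cor}

For example, $\beta=2$ and $\mu=-1$ give $A_N=\frac12$, in agreement with the exact value $(1-|z|^2)^{-1}$.

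For the Gaussian ensemble one has $\int\psi[f]'\rho=\frac12(f(1)+f(-1))-\hat f_0$ and $\int\log|E-x|\rho(x)dx=E^2-\frac12-\log2$. As $\eta,\eta'\to0$, (\ref{cov}) reduces to $\log4\eta$ on the diagonal and to $\log2|E-E'|$ off it. This gives the next result.

\begin{cor}
For $V=2x^2$, assume (\ref{sep}) and that all $y_p\to0$. Then
\begin{align*}
\Av{\prod_{p=1}^m\prod_{l=1}^N|z_p-x_l|^{2\mu_p}}\sim{}&\prod_pA(\mu_p)\varphi_{\mu_p}(y_p)\,N^{2\mu_p^2/\beta}\Big(2\sqrt{1-E_p^2}\Big)^{2\mu_p^2/\beta+(2/\beta-1)\mu_p}\\
&\times\prod_pe^{\mu_pN(2E_p^2-1-2\log2)}\prod_{p<p'}|2(E_p-E_{p'})|^{-4\mu_p\mu_{p'}/\beta}.
\end{align*}
\end{cor}

For $m=1$ and $2\mu\le-1$ this is the Berry--Keating prediction. If $2\mu_p>-1$, then $A(\mu_p)\varphi_{\mu_p}=\mathcal F(2\mu_p)$, and we may let $\eta_p\to0$ before $N\to\infty$, both here and in Theorem \ref{main}. The result is the Fisher--Hartwig formula for real root singularities. At $\beta=2$ the displayed formula is then that of Krasovsky \cite{Kr07}.

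\section{The Jacobi ensemble}

From now on $\varphi_\mu$, $j$, $\delta$ and $I_n$ refer to the edge case. The thresholds are $k_l=b+1+\beta(l-1)$. (The arXiv version of \cite{FK04} has $b+2$ in place of $b+1$; the case $N=1$ shows that this is a slip.) For $x=\cosh^2(\eta/2)$, put
\[
G^{\rm J}_N(x)=\Big(\frac{e^\eta}4\Big)^{2\mu N}(1-e^{-2\eta})^{-4\mu^2/\beta}(1-e^{-\eta})^{-2\mu\alpha_0/\beta}(1+e^{-\eta})^{-2\mu\alpha_\pi/\beta},
\]
and let $\kappa=2\mu(2\mu+\alpha_0)/\beta$.

\begin{thm}\label{edge}
There is a continuous positive function $\Psi^{\rm J}_\mu$ on $(0,\infty)$, depending only on $\beta,b,\mu$, such that, uniformly for $0<\eta\le1$,
\[
\Av{\prod_{l=1}^N(x-x_l)^{2\mu}}_{{\rm J}\beta{\rm E}_N}\mathop{\sim}_{N\to\infty}G^{\rm J}_N(x)\,\Psi^{\rm J}_\mu\big(N^2(x-1)\big).
\]
It tends to $1$ at infinity and is asymptotic to a positive multiple of $y^{\kappa/2}\varphi_\mu(y)$ as $y\to0$. Uniformly in $N\ge\max(j,1)$, as $N^2(x-1)\to0^+$,
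\begin{equation}\label{edgesmall}
\Av{\prod_{l=1}^N(x-x_l)^{2\mu}}_{{\rm J}\beta{\rm E}_N}\sim A^{\rm J}_NN^{2\delta}\varphi_\mu\big(N^2(x-1)\big).
\end{equation}
\end{thm}

\begin{proof}
Put $y=N^2(x-1)$ and $t_l=N^2(1-x_l)$. The process $\{t_l\}$ converges to the hard edge process, whose law depends only on $\beta$ and $b$ \cite{HM12,LV22}. This replaces Proposition \ref{local}.

Suppose first that $y\ge L$. In the notation of (\ref{sym}),
\[
\prod_l(x-x_l)^{2\mu}=(e^\eta/4)^{2\mu N}e^{\sigma(f)/2},\qquad f=4\mu\ell_{i\eta}.
\]
Use the circular map $T$ of Proposition \ref{transport} for this $f$ and $2N$ points, with no added constant. It is odd and fixes $0$ and $\pi$. By (\ref{sym}), the exponent in (\ref{cv}) becomes
\[
\frac12\Big(\sigma(f\circ T)+J+\sum_{x_0\in\{0,\pi\}}\alpha_{x_0}\,\sigma\big(K(\cdot,x_0)\big)\Big).
\]
The identity (\ref{exact}) holds for every configuration, so it applies to the first two terms. Since $2N\Xi u=-f/\beta$,
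\[
\sigma\big(K(\cdot,x_0)\big)=-\frac{f(x_0)}\beta+2N\int(q^2K_2)(x',x_0)\,\rho\,dx'+\xi\big(K(\cdot,x_0)\big).
\]
The terms $-f(x_0)/\beta$, together with $G_{2N}[f]$ and the prefactor, make up $G_N^{\rm J}(x)$. By (\ref{qbound}), $q^2K_2$ and $\partial K(\cdot,x_0)$ are $O(\Phi_1)$. So the other two terms obey the same bounds as $\Theta_1$. They have local limits for $x_0=0$ and tend to zero for $x_0=\pi$. The proof of Proposition \ref{transport} now applies with $\tau_1=0$, and yields limits depending only on $\beta,b,\mu$ and $\lim y$.

For $y<L$, put $x^*=1+L/N^2$ and weight the ensemble by $\prod_l(x^*-x_l)^{2\mu}$. Condition on the $t_l>1$, and let $n$ be the number of the others. (If $1$ is a fixed atom of the limit process, use another window; Lemmas \ref{cluster} and \ref{crude} rescale.) The ratio of the averages at $x$ and at $x^*$ is exactly $\av{e^BI_n(w,y)/I_n(w,L)}_*$, where
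\[
B=2\mu\sum_{t_l>1}\log\frac{t_l+y}{t_l+L},\qquad w(t)=\Big(1-\frac t{N^2}\Big)^a\prod_{t_l>1}\Big(1-\frac t{t_l}\Big)^\beta .
\]
Proposition \ref{count} for the weighted ensemble gives $\|\sum_{t_l>R}t_l^{-1}\|_\nu\le C\sqrt{\nu/R}$ for $R\ge1$, and $\|n\|_\nu\le C\sqrt\nu$. Hence $(n,B,w)$ converges in law, and Lemmas \ref{cluster} and \ref{crude} justify passing to the limit as in (\ref{cond}). Also
\[
G_N^{\rm J}(x)/G_N^{\rm J}(x^*)\sim e^{4\mu(\sqrt y-\sqrt L)}(L/y)^{\kappa/2}.
\]
As in Theorem \ref{main}, we obtain $\Psi^{\rm J}_\mu$. We also find that the average, divided by $G_N^{\rm J}(x)y^{\kappa/2}\varphi_\mu(y)$, has the same finite limit along all sequences $N\to\infty$, $y\to0$.

It remains to show that this limit is positive. Stirling's formula gives
\[
\frac{S_N(a,b+\gamma)}{S_N(a,b)}\asymp4^{-\gamma N}N^{\gamma(\gamma+\alpha_0)/\beta},\qquad
\frac{NS_{N-1}(a,b+\beta)}{S_N(a,b)}\asymp N^{2b+2}.
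\]
Use the second estimate $j$ times, and then the first with $b+\beta j$ in place of $b$ and $\gamma=-k$. This gives $A_N^{\rm J}\asymp4^{kN}N^{\kappa-2\delta}$. On the other hand, $G_N^{\rm J}(x)y^{\kappa/2}\asymp4^{kN}N^\kappa$ for small $y$. Evaluating the limit by (\ref{fixedN}) now proves both its positivity and (\ref{edgesmall}).
\end{proof}

The groups $Sp(N)$ (of $2N\times2N$ matrices) and $O^+(2N)$ correspond to $\beta=2$, with $a=b=\frac12$ and $a=b=-\frac12$ respectively. For these groups $\det(zI-U)=(4z)^N\prod_l(x-x_l)$, where $x=(1+z)^2/4z$. Thus (\ref{edgesmall}) has the following consequence.

\begin{cor}
For $G=Sp(N)$ or $O^+(2N)$, uniformly in $N\ge\max(j,1)$, as $N\epsilon\to0^+$,
\[
\Av{|\det((1+\epsilon)I-U)|^{2\mu}}_{U\in G}\sim4^{2\mu N}A_N^{\rm J}N^{2\delta}\varphi_\mu(N^2\epsilon^2/4).
\]
Here $\delta=j(k-j-\frac12)$ for $Sp(N)$ and $\delta=j(k-j+\frac12)$ for $O^+(2N)$, with $j$ given by (\ref{jdelta}).
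\end{cor}

\end{document}
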